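\documentclass[reqno,a4paper]{amsart}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\bchi}{\bar\chi}
\newcommand{\bom}{\bar\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[The Harris criterion for long-range Ising models]
{The Harris criterion and quenched scaling limits of disordered long-range Ising models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Harris criterion, quenched disorder, long-range Ising model, fractional Gaussian field}
\subjclass[2020]{Primary: 82B44, 82B27; secondary: 60K35, 60F05}

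\begin{abstract}
We study the ferromagnetic Ising model on $\Z^d$ with couplings $|x-y|^{-d-\alpha}$, perturbed by independent random bond strengths and by site dilution. For $\alpha<\min\{2,d/2\}$, the Harris criterion predicts that weak quenched disorder leaves the critical behavior unchanged. We prove this prediction at the level of the scaling limit. For almost every realization of sufficiently weak disorder, the critical spin field converges to the same fractional Gaussian field as in the pure model, up to an explicit amplitude. We also identify the massive near-critical limits and show that the susceptibility exponent equals one. The pure model needs no small parameter, and dimensions one, two and three are included.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}

We determine the critical scaling limit of a class of Ising ferromagnets with frozen impurities. Harris \cite{Harris} argued in 1974 that a critical point with correlation length exponent $\nu$ is stable under weak disorder if $d\nu>2$. His argument compares the distance to the critical temperature with the typical fluctuation of the temperature in a correlation volume, and it disregards atypical regions. Such regions do matter. At the critical point of the disordered system there are arbitrarily large domains which are locally ordered. They are the mechanism behind Griffiths singularities \cite{Griffiths}, and in some models they are predicted to change the transition even though $d\nu>2$; see \cite{VojtaHoyos}.

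Rigorous results on the criterion are scarce. Chayes, Chayes, Fisher and Spencer \cite{CCFS} proved that a finite-size exponent of a disordered system obeys $\nu\ge2/d$, which gives no information on stability. Stability is well understood for pinning models \cite{Giacomin}. For the planar Ising model, which is the marginal case $d\nu=2$, convergence of weakly disordered interfaces to $\mathrm{SLE}_3$ has recently been announced \cite{OpenAI}. We are not aware of a published determination of the critical behavior of an Ising model on $\Z^d$ with independent disorder in the regime $d\nu>2$. The usual tools rely on translation invariance: reflection positivity is lost, and for the difficulty of the lace expansion in a random environment we refer to \cite{ChinoSakai}.

The long-range model with couplings $|x-y|^{-d-\alpha}$ realizes the regime $d\nu>2$ in every dimension. For $\alpha<\min\{2,d/2\}$, its predicted exponents are $\gamma=1$, $\eta=2-\alpha$ and $\nu=1/\alpha$ \cite{FMN}, so that Harris's inequality reads $d>2\alpha$. In the absence of disorder, mean-field behavior was proved by reflection positivity in \cite{AF}, and by the lace expansion for spread-out couplings in \cite{HHS,ChenSakai}. Gaussianity of the scaling limits was proved in \cite{Panis}.

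\subsection{Main results}

Let $J(x)\coloneqq|x|^{-d-\alpha}$ for $x\in\Z^d\setminus\{0\}$ and $J(0)\coloneqq0$. The disorder consists of two independent families, defined on a probability space with measure $\P$:
\begin{itemize}
\item i.i.d.\ occupation variables $n_x\in\{0,1\}$, indexed by the sites;
\item i.i.d.\ bond strengths $\omega_{xy}=\omega_{yx}\in[0,1]$, with mean $\bom$.
\end{itemize}
Its strength is $\delta\coloneqq\P(n_0=0)+1-\bom$. Small $\delta$ covers weak site dilution, weak bond dilution and, after a rescaling of the temperature, small bounded perturbations of all couplings.

For $\sigma\in\{\pm1\}^{\Z^d}$ put $s_x\coloneqq n_x\sigma_x$. Let $\langle\cdot\rangle_\beta$ be the infinite-volume state with free boundary conditions and formal weight
\[
\exp\Bigl(\beta\sum_{\{x,y\}}J(x-y)\,\omega_{xy}\,s_xs_y\Bigr).
\]
The averaged susceptibility and the critical point are
\[
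\bchi(\beta)\coloneqq\E\sum_x\langle s_0s_x\rangle_\beta,
\qquad
\beta_c\coloneqq\sup\{\beta:\bchi(\beta)<\infty\}.
\]
For $f\in C_c(\R^d)$ and $R\ge1$ we set
\[
\Phi_R(f)\coloneqq R^{-(d+\alpha)/2}\sum_xf(x/R)\,s_x .
\]
Finally, $c_{d,\alpha}\coloneqq\int_{\R^d}(1-\cos x_1)|x|^{-d-\alpha}\,dx$.

\begin{theorem}[Irrelevance of weak disorder]\label{thm:main}
Let $d\ge1$ and $0<\alpha<\min\{2,d/2\}$. There is $\delta_0>0$, depending only on $d$ and $\alpha$, such that the following holds whenever $\delta\le\delta_0$.
\begin{enumerate}[(a)]
\item We have $0<\beta_c<\infty$. The function $\bchi$ is continuous and strictly increasing on $[0,\beta_c)$, and on this interval
\[
\bchi(\beta)\asymp\frac1{\beta_c-\beta},
\qquad
\E\Bigl(\sum_x\langle s_0s_x\rangle_\beta\Bigr)^4\asymp\bchi(\beta)^4 .
\]
\item Fix $m\ge0$. Put $\beta_R\coloneqq\beta_c$ if $m=0$; otherwise define $\beta_R$, for large $R$, by $\bchi(\beta_R)=R^\alpha/m$. For $\P$-almost every disorder, the finite-dimensional distributions of $\Phi_R$ under $\langle\cdot\rangle_{\beta_R}$ converge, as $R\to\infty$, to those of the centered Gaussian field with variance
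\begin{equation}\label{eq:V}
V(f)\coloneqq\int_{\R^d}\frac{|\hat f(\theta)|^2}{m+\beta_c\,\bom\,c_{d,\alpha}|\theta|^\alpha}\,\frac{d\theta}{(2\pi)^d}.
\end{equation}
\end{enumerate}
\end{theorem}

The pure model is the case $\delta=0$, so the disorder enters the limit only through the constant $\beta_c\bom$. Part (a) gives $\gamma=1$. The critical limit has covariance proportional to $|x-y|^{\alpha-d}$, which expresses $\eta=2-\alpha$. A mass appears on the scale $R\asymp(\beta_c-\beta)^{-1/\alpha}$, which expresses $\nu=1/\alpha$. We make no claim about $\beta>\beta_c$ or about strong disorder.

\subsection{Contributions}

Theorem~\ref{thm:main} confirms the Harris criterion for these models throughout the range $\alpha<\min\{2,d/2\}$. It holds at a fixed disorder strength, and it identifies the scaling limit in addition to the exponents. In contrast with \cite{HHS,ChenSakai}, the interaction is not assumed to be spread out.

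We truncate the interaction at range $r$ and follow the averaged two-point function as $r$ grows. This real-space flow is borrowed from Hutchcroft's work on long-range percolation \cite{Hutchcroft}. Its derivative is controlled by a classical pair of inequalities, whose use for translation-invariant models has been systematized in \cite{DMPS}. The disorder produces an error of relative size $r^{2\alpha-d}$, provided that the local susceptibility has high moments comparable to the corresponding powers of its mean.

The main new ingredient is the proof of these moment bounds. A direct variance estimate does not close, because it bounds each moment by one of twice the order. We instead apply a concentration inequality to a supremum over all \emph{well-behaved sub-environments}, and then restore the few exceptional sites at a small cost. The tolerance of a bounded number of exceptional regions is taken from multiscale analysis \cite{vDK}. The passage to infinite volume is a decoupling argument in the style of \cite{ASFH}.

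\subsection{Outline}

Section~\ref{sec:prelim} collects notation and inequalities. In Section~\ref{sec:limit} we state the intermediate results on the flow and deduce Theorem~\ref{thm:main} from them. Section~\ref{sec:moments} establishes the moment bounds, and Section~\ref{sec:flow} uses them to analyze the flow. Open questions are listed in Section~\ref{sec:outlook}. Appendix~\ref{app} contains three postponed proofs.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

We set $\kappa\coloneqq d-2\alpha>0$ and $B_R\coloneqq\{x\in\Z^d:|x|\le R\}$. We write $|\cdot|_q$ for the norm of $\ell^q(\Z^d)$, $(\cdot,\cdot)$ for the $\ell^2$-pairing, and $\|\cdot\|_q$ for the norm of $L^q(\P)$. Functions of two sites are multiplied as matrices, and $J$ also denotes the matrix $J(x-y)$. Implicit constants depend only on $d$ and $\alpha$, except that in Section~\ref{sec:limit} they may also depend on the test function and on the parameters shown as subscripts. By \emph{mass transport} we mean the identity $\E\sum_yF(0,y)=\E\sum_yF(y,0)$ for nonnegative translation-covariant $F$.

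An \emph{environment} is a pair $e=(n,\omega)$, and environments are ordered coordinatewise. To \emph{vacate} a site is to set $n_x=0$. A superscript $U$ means that all sites outside $U$ are vacated, and a superscript $\setminus U$ means that the sites of $U$ are vacated.

We fix $\beta_1$ so large that $\limsup_{|x|\to\infty}\langle\sigma_0\sigma_x\rangle_{\beta_1}>0$ in the pure model. This is possible by the Peierls argument if $d\ge2$, and by Dyson's theorem \cite{Dyson} if $d=1$. Throughout, $\beta\le\beta_1$.

\subsection{Correlation inequalities}

Given $n$ and symmetric couplings $0\le K\le\beta_1J$, let $G_K(x,y)\coloneqq\langle s_xs_y\rangle\in[0,1]$. By the Griffiths inequalities, all correlations are nonnegative and increase with $K$ and $n$. We use the following facts, which pass to infinite volume by monotone convergence.

Newman's Gaussian inequality \cite{NewmanG} states that $\langle s_xF\rangle\le\sum_a\langle s_xs_a\rangle\langle\partial_aF\rangle$ for polynomials $F$ with nonnegative coefficients. Let $K'\le K$, and apply it under $K'$ to the power series $F=s_y\exp\frac12(s,(K-K')s)$. This gives the Simon--Lieb type bound
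\begin{equation}\label{eq:SL}
G_K\le G_{K'}+G_{K'}(K-K')G_K ,
\end{equation}
as well as its transpose.

The Lebowitz inequality \cite{Lebowitz} and the tree bound \cite{Aizenman} state that the fourth joint cumulant of the spins satisfies
\begin{equation}\label{eq:tree}
0\le-U_4(x_1,\dots,x_4)\le2\sum_w\prod_{i=1}^4G(w,x_i).
\end{equation}
Consequently, if $K$ increases at the rate $k\ge0$, then
\begin{equation}\label{eq:der}
0\le(GkG)(x,y)-\partial G(x,y)\le\sum_wG(x,w)G(w,y)\,(GkG)(w,w).
\end{equation}
In infinite volume, differential inequalities are understood in integrated form.

If $X=(f,s)$ with $f\ge0$ has fourth cumulant $-u$, then the Lee--Yang theorem yields \cite{NewmanLY}
\begin{equation}\label{eq:LY}
\exp\bigl(\tfrac12\langle X^2\rangle-\tfrac1{24}u\bigr)\le\langle e^X\rangle\le\exp\bigl(\tfrac12\langle X^2\rangle\bigr).
\end{equation}

\subsection{Truncated interactions and the influence of a site}

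For $r\ge1$ let
\[
\psi(t)\coloneqq\min\{1,(2-t)_+\},\qquad J_r(x)\coloneqq J(x)\psi(|x|/r),\qquad j_r\coloneqq r\partial_rJ_r .
\]
Then $J_r$ has range at most $2r$, and $j_r\le2J$ is supported in $r\le|x|\le2r$. Moreover,
\[
|J-J_r|_1\asymp r^{-\alpha},\qquad|J-J_r|_2\lesssim r^{-\alpha-d/2},\qquad|J-J_r|_\infty\lesssim r^{-\alpha-d},
\]
and $j_r$ obeys the same upper bounds.

Let $G_r$ be the two-point function with couplings $\beta J_r\omega$, so that $G_r\uparrow G_\infty$. We put
\[
\chi_r(x)\coloneqq\sum_yG_r(x,y),\qquad\bar G_r(x)\coloneqq\E G_r(0,x),\qquad\bchi_r\coloneqq\E\chi_r(0).
\]
By \eqref{eq:SL}, the increments $\Delta_s\coloneqq G_{2s}-G_s$ satisfy
\begin{equation}\label{eq:incr}
0\le\Delta_s(x,y)\lesssim s^{-d-\alpha}\chi_{2s}(x)\chi_{2s}(y).
\end{equation}

Assign each bond to its lexicographically smaller endpoint, and let $\zeta_z$ consist of $n_z$ and the bond strengths assigned to $z$. The $\zeta_z$ are independent, and $G_r^U$ depends only on $(\zeta_z)_{z\in U}$. The influence of $\zeta_z$ at range $r$ is measured by
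\[
H_z(x)\coloneqq\mathbf 1_{x=z}+\beta\sum_{|b-z|\le2r}J(z-b)\,G_r^{\setminus z}(b,x),\qquad h_z\coloneqq|H_z|_1 .
\]
Note that $\|h_0\|_q\lesssim1+\|\chi_r(0)\|_q$.

\begin{lemma}\label{lem:infl}
In every environment we have $G_r(z,x)\le H_z(x)$ and
\[
0\le G_r(x,y)-G_r^{\setminus z}(x,y)\le H_z(x)H_z(y).
\]
Moreover,
\begin{equation}\label{eq:cov}
\bigl|\Cov\bigl(G_r(x,y),G_r(x',y')\bigr)\bigr|\le\sum_z\E\bigl[H_z(x)H_z(y)H_z(x')H_z(y')\bigr].
\end{equation}
\end{lemma}

The proof is in Appendix~\ref{app}. We also use the following concentration inequality \cite[Theorem~6.7]{BLM}. Let $Z$ be a function of finitely many independent variables, and let $Z_i$ be its infimum over the $i$th one. Then
\begin{equation}\label{eq:BLM}
\sum_i(Z-Z_i)^2\le v\quad\Longrightarrow\quad\P(Z>\E Z+t)\le e^{-t^2/2v}\quad\text{for }t>0 .
\end{equation}

\section{The quenched scaling limit}\label{sec:limit}

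\subsection{Intermediate results}

Let $\hat G_r(k)\coloneqq\sum_x\bar G_r(x)\cos(k\cdot x)$, define $\hat\jmath_r$ in the same way, and put $S_r\coloneqq\sum_x|x|^2\bar G_r(x)$. The next theorem is proved in Sections~\ref{sec:moments} and~\ref{sec:flow}.

\begin{theorem}\label{thm:flow}
There are $r_0$ and $\delta_0>0$ such that, if $\delta\le\delta_0$, then $0<\beta_c<\beta_1$ and $\bchi(\beta_c)=\infty$. Furthermore, for all $\beta\le\beta_c$ and $r\ge r_0$:
\begin{enumerate}[(i)]
\item $\|\chi_r(0)\|_4\lesssim\bchi_r\lesssim r^\alpha$;
\item $1/\bchi_r=1/\bchi+\beta\bom|J-J_r|_1+O(r^{-\alpha-\kappa/2})$;
\item $r\partial_r\hat G_r(k)=\beta\bom\,\hat\jmath_r(k)\hat G_r(k)^2+O(r^{-\alpha-\kappa/2}\bchi_r^2)$, uniformly in $k$;
\item $S_r\lesssim r^{2-\alpha}\bchi_r^2$;
\item $1/\bchi(\beta')-1/\bchi(\beta)\asymp\beta-\beta'$ for $0\le\beta'<\beta$.
\end{enumerate}
\end{theorem}

\subsection{Proof of convergence}

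\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (a) follows from (v) and, by letting $r\to\infty$, from (i) and Jensen's inequality. For (b), take $\beta=\beta_R$, so that $\beta_R\uparrow\beta_c$ and $R^\alpha/\bchi(\beta_R)=m$. Fix $0\le f\in C_c(\R^d)$ and $\lambda\ge1$, and put $f_R\coloneqq f(\cdot/R)$. Let $v_R$ be the variance of $\Phi_R(f)$ in the full model. Let $v_{R,\lambda}$ and $-u_{R,\lambda}$ be its variance and fourth cumulant in the model truncated at $\lambda R$.

\smallskip
\textbf{Step 1} (The averaged covariance).
Fix $\theta\in\R^d$, and put $k\coloneqq\theta/R$ and $D_r\coloneqq1/\hat G_r(k)-1/\bchi_r$. By (iv),
\[
0\le\bchi_r-\hat G_r(k)\lesssim_\theta R^{-2}r^{2-\alpha}\bchi_r^2 .
\]
For small $a>0$, this and (i) give $\hat G_{aR}(k)\ge\bchi_{aR}/2$ and $D_{aR}\lesssim_\theta a^{2-\alpha}R^{-\alpha}$.

Now let $r$ increase from $aR$ to $\lambda R$. As long as $D_r\le C_1R^{-\alpha}$, the ratio $\bchi_r/\hat G_r(k)=1+\bchi_rD_r$ stays bounded. Hence (iii), applied at $k$ and at $0$, gives
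\[
r\partial_rD_r=\beta\bom\sum_xj_r(x)(1-\cos k\cdot x)+O_{a,\lambda,C_1}(R^{-\alpha-\kappa/2}).
\]
The first term integrates to $O_\theta(R^{-\alpha})$. So if $C_1$ and then $R$ are large, the bound on $D_r$ persists up to $\lambda R$. We integrate, use (ii), and let first $R\to\infty$ and then $a\to0$. This yields
\[
\frac{R^\alpha}{\hat G_{\lambda R}(\theta/R)}\longrightarrow
A_\lambda(\theta)\coloneqq m+\beta_c\bom\int_{\R^d}\frac{1-\psi(|x|/\lambda)\cos\theta\cdot x}{|x|^{d+\alpha}}\,dx .
\]
By L\'evy's continuity theorem, the finite measures with mass $R^{-\alpha}\bar G_{\lambda R}(x)$ at $x/R$ converge weakly to the measure with Fourier transform $1/A_\lambda$. Therefore
\[
\E v_{R,\lambda}\longrightarrow V_\lambda(f)\coloneqq(2\pi)^{-d}\int|\hat f|^2/A_\lambda .
\]
Since $1-\psi\cos\ge\frac12(1-\cos)$, we have $A_\lambda(\theta)\gtrsim|\theta|^\alpha$. By dominated convergence, $V_\lambda(f)\to V(f)$ as $\lambda\to\infty$.

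\smallskip
\textbf{Step 2} (Concentration and the fourth cumulant).
By \eqref{eq:tree}, Lemma~\ref{lem:infl}, mass transport and (i),
\[
\Var v_{R,\lambda}+\E u_{R,\lambda}
\lesssim R^{-2d-2\alpha}\sum_z\E(H_z,f_R)^4
\lesssim R^{-d-2\alpha}\,\E h_0^4\lesssim_\lambda R^{-\kappa}.
\]

\smallskip
\textbf{Step 3} (Removal of the truncation).
For $s=2^i\lambda R$ with $i\ge0$, put $Y_s\coloneqq(f_R,\chi_{2s})$. By \eqref{eq:incr},
\[
0\le v_R-v_{R,\lambda}\lesssim R^{-d-\alpha}\sum_ss^{-d-\alpha}Y_s^2 .
\]
By (i), $\|Y_s\|_2\lesssim R^ds^\alpha$. By \eqref{eq:cov} and mass transport, $\Var Y_s\lesssim R^ds^{4\alpha}$. A weighted geometric mean of these bounds gives
\[
\Var Y_s\lesssim R^{2d}s^{2\alpha}R^{-\kappa/4}(s/R)^{\alpha/2}.
\]
We insert $Y_s^2\le2(\E Y_s)^2+2(Y_s-\E Y_s)^2$ and use $d-\alpha>\alpha$ to obtain
\[
v_R-v_{R,\lambda}\le C\lambda^{\alpha-d}+Z_{R,\lambda},\qquad Z_{R,\lambda}\ge0,\quad\E Z_{R,\lambda}\lesssim R^{-\kappa/4},
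\]
where $C$ does not depend on $\lambda$.

\smallskip
\textbf{Step 4} (Conclusion).
By \eqref{eq:LY} and the Griffiths inequalities,
\[
\exp\bigl(\tfrac12v_{R,\lambda}-\tfrac1{24}u_{R,\lambda}\bigr)\le\langle e^{\Phi_R(f)}\rangle_{\beta_R}\le\exp\bigl(\tfrac12v_R\bigr).
\]
Steps 1--3 and the Borel--Cantelli lemma, with $\lambda\to\infty$ along the integers, show that almost surely
\begin{equation}\label{eq:laplace}
\langle e^{\Phi_R(f)}\rangle_{\beta_R}\longrightarrow e^{V(f)/2}
\end{equation}
along $R_i\coloneqq(1+b)^i$, for any fixed $b>0$.

The left-hand side increases with $\beta$ and with the nonnegative coefficients of the spins. For $R\in[R_i,R_{i+1}]$, it therefore lies between the corresponding quantities for $(R_i,f^-)$ and $(R_{i+1},f^+)$. Here $f^\pm\ge0$ can be chosen independently of $i$, with bounded supports, and so that $f^\pm\to f$ uniformly as $b\to0$. Since $V(f)\lesssim\|f\|_{L^1}^2+\|f\|_{L^2}^2$, it follows that \eqref{eq:laplace} holds as $R\to\infty$ through all real values. Approximation from above and below by members of a countable family shows that the null set can be chosen independently of $f\ge0$.

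For $f_1,\dots,f_l\ge0$, the vector $(\Phi_R(f_i))_i$ is symmetric, and its exponential moments stay bounded as $R\to\infty$. Any subsequential limit thus has an entire Laplace transform. By \eqref{eq:laplace}, this transform is the Gaussian one on the positive orthant, and hence everywhere. Test functions of arbitrary sign follow by linearity.
\end{proof}

\subsection{Discussion of the assumptions}

Harris's inequality $\kappa>0$ makes the errors in the flow summable over scales. The condition $\alpha<2$ ensures that bonds much shorter than $R$ do not contribute to the dependence on $\theta$ in Step~1. The smallness of $\delta$ is used only in Lemma~\ref{lem:init}, which compares the disordered and pure models at a single range $r_0$.

\section{Moments of the local susceptibility}\label{sec:moments}

\subsection{The initial scale}

We fix
\[
\eps\coloneqq\frac{\min\{\kappa,1\}}{100},\quad N\coloneqq\Bigl\lceil\frac{5d+2}\eps\Bigr\rceil,\quad p\coloneqq\Bigl\lceil\frac{66d}\eps\Bigr\rceil,\quad q\coloneqq(10d+1)(N+p).
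\]
Put $\beta_-\coloneqq1/(2|J|_1)$. For $\beta\le\beta_-$, inequality \eqref{eq:SL} with $K'=0$ gives $\chi_r(x)\le2$. Choose $M\ge4$ such that $\beta_-|J-J_r|_1\ge8/(Mr^\alpha)$ for all $r\ge1$.

\begin{lemma}\label{lem:init}
For arbitrarily large $r_0$ there are $\beta_0\in(\beta_-,\beta_1]$ and $\delta_0\in(0,\frac12]$ with the following properties. If $\delta\le\delta_0$, then $\bchi_{r_0}(\beta_0)>Mr_0^\alpha$, and $\chi_{r_0}(x)\le2\bchi_{r_0}$ for all $\beta\le\beta_0$, all $x$ and all environments.
\end{lemma}

The proof is in Appendix~\ref{app}. We take $r_0$ large and $\delta\le\delta_0$, so that $\bom\ge\frac12$ and $\bchi_r\ge\frac12$. The implicit constants in this section and in Proposition~\ref{prop:riccati}(a) do not depend on $r_0$. For $r\ge r_0$ we consider the condition
\begin{equation}\tag{H$_r$}
\beta\le\beta_0\quad\text{and}\quad\bchi_s\le Ms^\alpha\quad\text{for all }s\in[r_0,r].
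\end{equation}

\subsection{A tail estimate in finite volume}

We call a site $x$ \emph{$r$-good} if all row sums of $G_r^{x+B_{r^5}}$ are at most $r^\eps\bchi_r$. The next lemma is also proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:loc}
If \textup{(H$_r$)} holds and $x$ is $r$-good, then
\[
\sum_{|a-x|>r^5/2}G_r^{x+B_{r^5}}(x,a)\le e^{-r}.
\]
\end{lemma}

\begin{proposition}\label{prop:tail}
If \textup{(H$_r$)} holds, then $\P(0\text{ is not $r$-good})\le r^{-q}$.
\end{proposition}

\begin{proof}
Put $\rho\coloneqq\max\{r_0,r^{1/N}\}$ and $\Lambda\coloneqq B_{r^5}$. We use induction over the intervals $r\le r_0^{N^i}$, so we may assume the claim at range $\rho$ whenever $\rho>r_0$. Primes indicate quantities computed in an environment $e'$ which is vacant outside $\Lambda$.

\smallskip
\textbf{Step 1} (Exceptional sites).
If $\rho=r_0$, put $W\coloneqq\emptyset$ and $L\coloneqq2$. Otherwise, let $W$ be the set of sites in $\Lambda$ which are not $\rho$-good, and put $L\coloneqq2\rho^\eps$.

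Sites at mutual distance greater than $2\rho^5$ are $\rho$-good independently. Hence $W$ contains $q+1$ such sites with probability at most $(|\Lambda|\rho^{-q})^{q+1}\le\frac12r^{-q}$. Outside this event, $|W|\lesssim\rho^{5d}$.

Let $e^\circ$ be the actual environment with $W$ and the complement of $\Lambda$ vacated. We claim that
\begin{equation}\label{eq:small}
\max_x\chi'_\rho(x)\le L\bchi_\rho\qquad\text{for all }e'\le e^\circ .
\end{equation}
For $\rho=r_0$ this is Lemma~\ref{lem:init}. Otherwise, any occupied site $x$ is $\rho$-good. Apply \eqref{eq:SL} with $K'$ consisting of the bonds inside $x+B_{\rho^5}$. By Lemma~\ref{lem:loc} and the bound $\chi'_\rho\le|\Lambda|$, we get $\chi'_\rho(x)\le\rho^\eps\bchi_\rho+Ce^{-\rho}|\Lambda|$. This proves \eqref{eq:small}, since $|\Lambda|\lesssim\rho^{5dN}$.

\smallskip
\textbf{Step 2} (Well-behaved environments).
Let $\mathcal T$ consist of $r$ and the numbers $2^i\rho\le r$ with $i\ge0$. Put $A\coloneqq L\rho^{\eps/2}$ and
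\[
\mathcal D\coloneqq\bigl\{e':\ \max_x\chi'_s(x)\le A\bchi_s\ \text{ for all }s\in\mathcal T\bigr\}.
\]
Only bonds inside $\Lambda$ matter, so we regard $\mathcal D$ as a compact set. It is closed under passing to smaller environments. For $s\in\mathcal T$ and $a\in\Lambda$, put $\varphi\coloneqq(J-J_\rho)(\cdot-a)$ and $F_{s,a}(e')\coloneqq(\varphi,\chi'_s)$. We show that
\begin{equation}\label{eq:infl}
\sum_{z\in\Lambda}\bigl(F_{s,a}(e')-F_{s,a}(e'^{\,\setminus z})\bigr)^2\lesssim A^6\bchi_s^2\rho^{-d}\qquad\text{for }e'\in\mathcal D .
\end{equation}
By Lemma~\ref{lem:infl}, the difference at $z$ is at most $h'_z(H'_z,\varphi)$, where
\[
h'_z\lesssim A\bchi_s,\qquad(H'_z,\varphi)\le\varphi(z)+\beta(JG'_s\varphi)(z).
\]
Since $|\varphi|_2\lesssim\rho^{-d/2}$, it suffices to prove $|G'_s\varphi|_2\lesssim A^2\rho^{-d/2}$.

For $t\in\mathcal T$, the symmetric matrix $G'_t$ has norm at most $AMt^\alpha$ on $\ell^1$ and on $\ell^2$. In particular $|G'_\rho\varphi|_2\lesssim A\rho^{-d/2}$. For consecutive $t<t'$ in $\mathcal T$, inequality \eqref{eq:SL} and Young's inequality give
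\[
|(G'_{t'}-G'_t)\varphi|_2\lesssim At^\alpha\,|J-J_t|_2\,At^\alpha|\varphi|_1\lesssim A^2t^{-\kappa/2}\rho^{-\alpha}.
\]
Summing over $t$ proves \eqref{eq:infl}.

\smallskip
\textbf{Step 3} (Concentration).
With $e$ the actual environment, define
\[
Z_{s,a}\coloneqq\max\{F_{s,a}(e'):\ e'\in\mathcal D,\ e'\le e\}.
\]
By monotonicity, $\E Z_{s,a}\le|\varphi|_1\bchi_s\lesssim\rho^{-\alpha}\bchi_s$.

Let $e'$ be a maximizer. Then $e'^{\,\setminus z}$ remains admissible however $\zeta_z$ is changed. Hence \eqref{eq:infl} verifies the hypothesis of \eqref{eq:BLM} with $v\lesssim A^6\bchi_s^2\rho^{-d}$. We take $t=\rho^{-\alpha}\bchi_s$, for which $t^2/v\gtrsim\rho^{\kappa-9\eps}$. Since $r\le\rho^N$, a union bound shows that, with probability at least $1-\frac12r^{-q}$,
\begin{equation}\label{eq:Z}
Z_{s,a}\lesssim\rho^{-\alpha}\bchi_s\qquad\text{for all }s\in\mathcal T\text{ and }a\in\Lambda .
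\end{equation}

\smallskip
\textbf{Step 4} (Continuity argument).
Assume \eqref{eq:Z}, and let $e'\in\mathcal D$ with $e'\le e^\circ$. By \eqref{eq:SL} and \eqref{eq:small},
\[
\chi'_s(x)\le\chi'_\rho(x)\bigl(1+\beta\max_aF_{s,a}(e')\bigr)
\lesssim L\bchi_\rho(1+\rho^{-\alpha}\bchi_s)\lesssim L\bchi_s .
\]
The last step uses $\bchi_\rho\le\bchi_s$ and $\bchi_\rho\le M\rho^\alpha$. As $r_0$ is large, we conclude that $\chi'_s(x)\le\frac12A\bchi_s$.

Now multiply all bond strengths of $e^\circ$ by $\tau\in[0,1]$. The set of $\tau$ for which the resulting environment lies in $\mathcal D$ contains $0$ and is closed. By the strict improvement just shown, it is also open. Thus $e^\circ\in\mathcal D$.

\smallskip
\textbf{Step 5} (Restoring the exceptional sites).
If $\rho=r_0$, then $W$ is empty and $A\le r^\eps$, so $0$ is $r$-good. Otherwise, apply the transpose of \eqref{eq:SL}, with $K'$ obtained by deleting the bonds which meet $W$. Using $G\le1$, we find
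\[
\max_x\chi_r^\Lambda(x)\le(1+C|W|)(A\bchi_r+1)\le\rho^{5d+2}\bchi_r\le r^\eps\bchi_r .
\]
The two excluded events have total probability at most $r^{-q}$.
\end{proof}

\subsection{Infinite volume}

Put $T(x)\coloneqq\sum_yG_r(x,y)e^{|y-x|/r^5}$.

\begin{proposition}\label{prop:mom}
If \textup{(H$_r$)} holds, then $\|T(0)\|_p\lesssim r^\eps\bchi_r$. Moreover, $\|\chi_{r'}(0)\|_p$ is bounded for $(\beta',r')$ in a neighborhood of $(\beta,r)$, and $\bchi_{r'}(\beta')$ is continuous there.
\end{proposition}

\begin{proof}
We first work in an arbitrary finite volume, so that $\Theta\coloneqq\sup_x\|T(x)\|_p$ is finite. Let $B\coloneqq B_{r^5}$, $B^+\coloneqq B_{2r^5}$ and $E\coloneqq\sum_{|a|>r^5/2}G_r^B(0,a)$. By \eqref{eq:SL},
\[
G_r(0,y)\le G_r^B(0,y)+CE\max_{b\in B^+}G_r(b,y).
\]
Deleting the bonds which meet $B$ and using $G\le1$ gives, for $b\in B^+$,
\[
G_r(b,y)\lesssim\sum_{c\in B^+}\bigl(G_r^{\setminus B}(c,y)+\mathbf 1_{c=y}\bigr).
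\]
The variable $E$ is independent of $G_r^{\setminus B}$. The same argument applies around every site, whence
\[
\Theta\le C\|\chi_r^B(0)\|_p+C|B^+|\,\|E\|_p\,(\Theta+1).
\]
Proposition~\ref{prop:tail} and Lemma~\ref{lem:loc} yield
\[
\|\chi_r^B(0)\|_p\le r^\eps\bchi_r+|B|r^{-q/p},\qquad\|E\|_p\le e^{-r}+|B|r^{-q/p}.
\]
Since $q/p\ge10d+1$, the coefficient $C|B^+|\|E\|_p$ is at most $\frac14$. This proves the first claim, uniformly in the volume.

With $B$ fixed, $\|E\|_p$ is continuous in the parameters. The coefficient therefore stays below $\frac12$ nearby, which gives local boundedness. Continuity follows from \eqref{eq:SL} and mass transport: if the deterministic couplings increase by $k\ge0$, then the averaged susceptibility increases by at most $|k|_1\|\chi(0)\|_2^2$, with $\chi$ computed for the larger couplings.
\end{proof}

For any random field $Y\ge0$ we have $(G_rY)(0)\le T(0)\sup_ye^{-|y|/r^5}Y(y)$. Bounding the supremum by an $\ell^{p/3}$-norm and using $15d/p\le\eps$, we obtain under (H$_r$) that
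\begin{equation}\label{eq:GY}
\|(G_rY)(0)\|_4\lesssim r^{2\eps}\bchi_r\sup_y\|Y(y)\|_{p/3}.
\end{equation}

\section{The flow of the averaged two-point function}\label{sec:flow}

\subsection{The differential equation}

\begin{proposition}\label{prop:riccati}
If \textup{(H$_r$)} holds, then on $[r_0,r]$:
\begin{enumerate}[(a)]
\item Theorem~\ref{thm:flow}\textup{(iii)} holds;
\item Theorem~\ref{thm:flow}\textup{(iv)} holds.
\end{enumerate}
\end{proposition}

\begin{proof}
We omit the index $r$ and put $\mathcal E(x)\coloneqq\sum_z\E[h_z^2H_z(0)H_z(x)]$. We claim that
\begin{equation}\label{eq:flow}
\bigl|r\partial_r\bar G-\beta\bom\,\bar G*j*\bar G\bigr|\lesssim r^{-d-\alpha}\mathcal E\qquad\text{pointwise.}
\end{equation}
By \eqref{eq:der} and Lemma~\ref{lem:infl}, up to an error of this size, $r\partial_r\bar G(x)$ equals
\[
\beta\sum_{a,b}j(a-b)\,\E\bigl[G(0,a)\,\omega_{ab}\,G(b,x)\bigr].
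\]

We first replace $\omega_{ab}$ by $\bom$. By \eqref{eq:SL}, deleting the bond $ab$ changes $G(0,a)G(b,x)$ by at most
\[
Cr^{-d-\alpha}\bigl(G(0,a)+G(0,b)\bigr)\bigl(G(a,x)+G(b,x)\bigr).
\]
After the deletion, the product is independent of $\omega_{ab}$. Lemma~\ref{lem:infl} gives $G(a,\cdot)\le H_a$ and $\beta\sum_bj(a-b)G(b,\cdot)\lesssim h_aH_a$. The replacement therefore costs $O(r^{-d-\alpha}\mathcal E(x))$. By \eqref{eq:cov}, the same is true of replacing $\E[G(0,a)G(b,x)]$ by $\bar G(a)\bar G(x-b)$. This proves \eqref{eq:flow}.

By mass transport and Proposition~\ref{prop:mom}, $|\mathcal E|_1=\E h_0^4\lesssim r^{4\eps}\bchi_r^4$. Since $r^{-d-\alpha+4\eps}\bchi_r^2\lesssim r^{-\alpha-\kappa/2}$, part (a) follows.

For (b), put $Q\coloneqq\sum_x|x|^2H_0(x)$ and $\Sigma\coloneqq S_r+r^{2-\alpha}\bchi_r$. Then $\|Q\|_1\lesssim\Sigma$, and Proposition~\ref{prop:mom} gives $\|Q\|_2\lesssim r^{11}\Sigma$. By H\"older's inequality,
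\[
\sum_x|x|^2\mathcal E(x)\le4\,\E[h_0^3Q]\le4\|h_0\|_p^3\,\|Q\|_1^{1-6/p}\|Q\|_2^{6/p}\lesssim r^{4\eps}\bchi_r^3\,\Sigma .
\]
Summing \eqref{eq:flow} against $|x|^2$ therefore gives
\[
r\partial_rS_r=2\beta\bom|j_r|_1\bchi_rS_r+O\bigl(r^{2-\alpha}\bchi_r^2+r^{-\kappa/2}S_r\bigr).
\]
Together with (a) at $k=0$, this yields
\[
r\partial_r(S_r/\bchi_r^2)\lesssim r^{2-\alpha}+r^{-\kappa/2}S_r/\bchi_r^2 .
\]
The initial value at $r_0$ is bounded by Proposition~\ref{prop:mom}. Gr\"onwall's lemma and $\alpha<2$ conclude the proof.
\end{proof}

\subsection{Location of the critical point}

Let $\beta_*$ be the supremum of those $\beta$ for which (H$_r$) holds for all $r$. By monotone convergence, the supremum is attained. Moreover $\beta_-\le\beta_*<\beta_0$, by Lemma~\ref{lem:init}. For $\beta\le\beta_*$, Proposition~\ref{prop:riccati}(a) at $k=0$ reads
\begin{equation}\label{eq:inv}
r\partial_r(1/\bchi_r)=-\beta\bom|j_r|_1+O(r^{-\alpha-\kappa/2}).
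\end{equation}
Integration from $r$ to $\infty$ gives Theorem~\ref{thm:flow}(ii). By the choice of $M$, and because $r_0$ is large, it follows that
\begin{equation}\label{eq:half}
\bchi_r(\beta_*)\le\tfrac12Mr^\alpha\qquad\text{for all }r\ge r_0 .
\end{equation}

\begin{proposition}\label{prop:crit}
We have $\beta_*=\beta_c$ and $\bchi(\beta_c)=\infty$.
\end{proposition}

\begin{proof}
Suppose that $X\coloneqq\bchi(\beta_*)<\infty$, and fix $r_1\ge r_0$ with $r_1^\alpha/X$ large. Take $\beta$ slightly larger than $\beta_*$. By \eqref{eq:half} and the continuity estimate in the proof of Proposition~\ref{prop:mom}, which is uniform over ranges up to $r_1$, condition (H$_{r_1}$) holds at $\beta$, and $\bchi_{r_1}(\beta)\le2X$.

As long as (H$_r$) holds for $r\ge r_1$, equation \eqref{eq:inv} is valid at $\beta$ and gives
\[
\frac1{\bchi_r}\ge\frac1{2X}-Cr_1^{-\alpha}\ge\frac1{4X}.
\]
Hence $\bchi_r\le\frac12Mr^\alpha$. By continuity in $r$, condition (H$_r$) then holds for all $r$. This contradicts the definition of $\beta_*$, so $\bchi(\beta_*)=\infty$.

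If also $\bchi(\beta)=\infty$ for some $\beta<\beta_*$, then Theorem~\ref{thm:flow}(ii) gives
\[
\bchi_r(\beta)/\bchi_r(\beta_*)\longrightarrow\beta_*/\beta>1\qquad\text{as }r\to\infty .
\]
This contradicts monotonicity in $\beta$.
\end{proof}

It remains to prove the fourth moment bound in (i), and statement (v).

\subsection{The fourth moment}

Let $\beta\le\beta_c$, and put $\Gamma(a)\coloneqq\beta\sum_bj_r(a-b)\omega_{ab}\chi_r(b)$ and $g\coloneqq\beta\bom|j_r|_1\bchi_r$. We first show that
\begin{equation}\label{eq:Gamma}
\|\Gamma(0)-g\|_2\lesssim r^{-\kappa/2+2\eps}.
\end{equation}
The difference $(\Gamma(0)-g)/\beta$ is the sum of the three terms
\begin{gather*}
\bom\sum_bj_r(b)\bigl(\chi_r(b)-\bchi_r\bigr),\qquad
\sum_bj_r(b)(\omega_{0b}-\bom)\,\chi_r^{\setminus0}(b),\\
\sum_bj_r(b)(\omega_{0b}-\bom)\bigl(\chi_r-\chi_r^{\setminus0}\bigr)(b).
\end{gather*}
By \eqref{eq:cov}, the first has variance at most $|j_r|_\infty|j_r|_1\E h_0^4$. In the second, $\chi_r^{\setminus0}$ is independent of the $\omega_{0b}$, so its norm is at most $|j_r|_2\|\chi_r(0)\|_2$. By Lemma~\ref{lem:infl}, the third is bounded by $|j_r|_\infty h_0^2$. Proposition~\ref{prop:mom} now gives \eqref{eq:Gamma}.

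By \eqref{eq:der}, $r\partial_r\chi_r(0)\le(G_r\Gamma)(0)$. Mass transport, \eqref{eq:GY} and \eqref{eq:Gamma} imply
\begin{align*}
r\partial_r\E\chi_r(0)^4
&\le4g\,\E\chi_r(0)^4+4\,\E\bigl[|\Gamma(0)-g|\,(G_r\chi_r^3)(0)\bigr]\\
&\le\bigl(4g+Cr^{-\kappa/2+7\eps}\bigr)\,\E\chi_r(0)^4 ,
\end{align*}
where we also used $\bchi_r^4\le\E\chi_r(0)^4$. On the other hand, \eqref{eq:inv} gives $r\partial_r\log\bchi_r=g+O(r^{-\kappa/2})$. Both errors are integrable against $dr/r$, and $\chi_{r_0}(0)\le2\bchi_{r_0}$. Hence $\|\chi_r(0)\|_4\lesssim\bchi_r$, which completes (i).

\subsection{The susceptibility exponent}

We show that $\partial_\beta\bchi_r\asymp\bchi_r^2$ for $\beta\le\beta_c$, uniformly in large $r$. Integrating and letting $r\to\infty$ then gives (v). The upper bound follows from \eqref{eq:der}, mass transport and (i).

For the lower bound, fix $s_0\ge r_0$ and put $k\coloneqq J_{2s_0}-J_{s_0}$, so that $|k|_1\asymp s_0^{-\alpha}$. Let $r\ge2s_0$. By monotonicity we may increase only the part $k\le J_r$ of the couplings. Then \eqref{eq:der}, mass transport, the Harris--FKG inequality and (i) give
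\begin{equation}\label{eq:lower}
\begin{aligned}
\partial_\beta\bchi_r
&\ge\sum_bk(b)\,\E[\chi_r(0)\omega_{0b}\chi_r(b)]-\E\bigl[\chi_r(0)^2(G_\infty kG_\infty)(0,0)\bigr]\\
&\ge\bchi_r^2\bigl(\bom|k|_1-C\|(G_\infty kG_\infty)(0,0)\|_2\bigr).
\end{aligned}
\end{equation}
Write $G_\infty=G_{s_0}+\sum_s\Delta_s$, where $s$ runs over $2^is_0$ with $i\ge0$. By symmetry and \eqref{eq:incr},
\begin{align*}
(G_\infty kG_\infty)(0,0)
&\le(G_{s_0}kG_{s_0})(0,0)+2\sum_s(\Delta_skG_{2s})(0,0)\\
&\lesssim s_0^{-d-\alpha}\chi_{s_0}(0)^2+\sum_ss^{-d-\alpha}\chi_{2s}(0)\,\bigl(G_{2s}(k*\chi_{2s})\bigr)(0).
\end{align*}
By (i), \eqref{eq:GY} and Proposition~\ref{prop:mom}, the $L^2(\P)$-norm of this expression is at most
\[
Cs_0^{-\alpha-\kappa}+C|k|_1\sum_ss^{-\kappa+3\eps}\lesssim s_0^{-\alpha-\kappa/2}.
\]
For a sufficiently large fixed $s_0$, the bracket in \eqref{eq:lower} is thus bounded below by a positive constant. This proves (v) and completes the proof of Theorem~\ref{thm:flow}. \qed

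\section{Outlook}\label{sec:outlook}

Our argument needs one range at which the local susceptibility is already concentrated, and weak disorder supplies it. We do not know whether Theorem~\ref{thm:main} holds at every disorder strength. For $\alpha>2$ or finite-range interactions, short bonds contribute to the limiting covariance, so Step~1 in the proof of Theorem~\ref{thm:main} would need a different argument. At $d=2\alpha$ the errors in \eqref{eq:inv} are no longer negligible, and the disorder is expected to modify the logarithmic corrections.

\appendix

\section{Proofs of auxiliary results}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:infl}]
If $n_z=0$, the pointwise bounds are trivial. Otherwise, apply \eqref{eq:SL} with $K'$ obtained by deleting the bonds at $z$. For $x\ne z$ and any $y$, this gives
\[
G_r(x,y)\le G_r^{\setminus z}(x,y)+H_z(x)G_r(z,y).
\]
The choice $y=z$ shows that $G_r(x,z)\le H_z(x)$. Since $H_z(z)=1$, both pointwise bounds follow.

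For \eqref{eq:cov}, enumerate the sites and expand both variables in martingale differences with respect to $(\zeta_z)$. Let $\mathcal F$ be generated by the variables preceding $\zeta_z$. Neither $G_r^{\setminus z}$ nor $H_z$ depends on $\zeta_z$. The martingale difference of $G_r(x,y)$ at $z$ is therefore bounded in absolute value by $\E[H_z(x)H_z(y)\mid\mathcal F]$. The functions $H_z(\cdot)$ are increasing in the environment. By the conditional Harris--FKG inequality, the product of two such bounds is at most $\E[H_z(x)H_z(y)H_z(x')H_z(y')\mid\mathcal F]$. Taking expectations and summing over $z$ gives \eqref{eq:cov}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:init}]
Let $\chi^{\mathrm p}_r$ be the susceptibility of the pure truncated model. Suppose that $\chi^{\mathrm p}_s(\beta_1)\le2Ms^\alpha$ for all large $s$. Then, in the pure model, \eqref{eq:incr} gives $G_\infty-G_s\lesssim s^{\alpha-d}$, while $G_s(0,x)\to0$ as $|x|\to\infty$. This contradicts the choice of $\beta_1$. Hence $\chi^{\mathrm p}_{r_0}(\beta_1)>2Mr_0^\alpha$ for arbitrarily large $r_0$.

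By \eqref{eq:SL}, the reciprocal of the largest row sum in a finite volume is $|J|_1$-Lipschitz in $\beta$. The same is thus true of $1/\chi^{\mathrm p}_{r_0}$. So there is $\beta_0\in(\beta_-,\beta_1]$ with $\chi^{\mathrm p}_{r_0}(\beta_0)=2Mr_0^\alpha$.

Apply \eqref{eq:SL} on the fully occupied lattice, with $K=\beta J_{r_0}$ and $K'(x,y)=K(x,y)\omega_{xy}n_xn_y$. Summing and taking expectations gives
\[
\chi^{\mathrm p}_{r_0}\le\bchi_{r_0}+\delta+2\delta\beta_1|J|_1(\chi^{\mathrm p}_{r_0})^2 .
\]
For small $\delta$, it follows that $\bchi_{r_0}\ge\frac23\chi^{\mathrm p}_{r_0}$ for all $\beta\le\beta_0$. Since $\chi_{r_0}(x)\le\chi^{\mathrm p}_{r_0}$ in every environment, both claims follow.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:loc}]
Write $G\coloneqq G_r^{x+B_{r^5}}$. Its row sums are at most $X\coloneqq Mr^{\alpha+\eps}$. Put
\[
l\coloneqq\lceil2\beta_1|J|_1X\rceil,\qquad D\coloneqq2r(l+1),\qquad u_i\coloneqq\max_w\sum_{|y-w|>iD}G(w,y).
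\]
Given $w$, one of the $l$ shells $\{a:2r(i-1)<|a-w|\le2ri\}$, $1\le i\le l$, satisfies $\sum_aG(w,a)\le X/l$. Apply \eqref{eq:SL} with $K'$ consisting of the bonds inside the ball bounded by this shell. Every bond leaving the ball starts in the shell and ends within distance $D$ of $w$. Hence $u_i\le\frac12u_{i-1}$ for $i\ge1$, and so $u_i\le2^{-i}X$. As $D\lesssim r^{3.01}$, the choice $i=\lfloor r^5/2D\rfloor$ proves the claim for large $r_0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Aizenman} M.~Aizenman, \emph{Geometric analysis of $\varphi^4$ fields and Ising models. Parts I and II}, Comm. Math. Phys., 86 (1982), pp.~1--48.

\bibitem{AF} M.~Aizenman and R.~Fern\'andez, \emph{Critical exponents for long-range interactions}, Lett. Math. Phys., 16 (1988), pp.~39--49.

\bibitem{ASFH} M.~Aizenman, J.~H. Schenker, R.~M. Friedrich, and D.~Hundertmark, \emph{Finite-volume fractional-moment criteria for Anderson localization}, Comm. Math. Phys., 224 (2001), pp.~219--253.

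\bibitem{BLM} S.~Boucheron, G.~Lugosi, and P.~Massart, \emph{Concentration inequalities}, Oxford University Press, 2013.

\bibitem{CCFS} J.~T. Chayes, L.~Chayes, D.~S. Fisher, and T.~Spencer, \emph{Finite-size scaling and correlation lengths for disordered systems}, Phys. Rev. Lett., 57 (1986), pp.~2999--3002.

\bibitem{ChenSakai} L.-C. Chen and A.~Sakai, \emph{Critical two-point functions for long-range statistical-mechanical models in high dimensions}, Ann. Probab., 43 (2015), pp.~639--681.

\bibitem{ChinoSakai} Y.~Chino and A.~Sakai, \emph{The quenched critical point for self-avoiding walk on random conductors}, arXiv:1508.01262.

\bibitem{vDK} H.~von Dreifus and A.~Klein, \emph{A new proof of localization in the Anderson tight binding model}, Comm. Math. Phys., 124 (1989), pp.~285--299.

\bibitem{DMPS} H.~Duminil-Copin, A.~Markar, R.~Panis, and G.~Slade, \emph{A random walk approach to high-dimensional critical phenomena}, arXiv:2605.21438, 2026.

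\bibitem{Dyson} F.~J. Dyson, \emph{Existence of a phase-transition in a one-dimensional Ising ferromagnet}, Comm. Math. Phys., 12 (1969), pp.~91--107.

\bibitem{FMN} M.~E. Fisher, S.-k. Ma, and B.~G. Nickel, \emph{Critical exponents for long-range interactions}, Phys. Rev. Lett., 29 (1972), pp.~917--920.

\bibitem{Giacomin} G.~Giacomin, \emph{Disorder and critical phenomena through basic probability models}, Lecture Notes in Math. 2025, Springer, 2011.

\bibitem{Griffiths} R.~B. Griffiths, \emph{Nonanalytic behavior above the critical point in a random Ising ferromagnet}, Phys. Rev. Lett., 23 (1969), pp.~17--19.

\bibitem{Harris} A.~B. Harris, \emph{Effect of random defects on the critical behaviour of Ising models}, J. Phys. C, 7 (1974), pp.~1671--1692.

\bibitem{HHS} M.~Heydenreich, R.~van der Hofstad, and A.~Sakai, \emph{Mean-field behavior for long- and finite range Ising model, percolation and self-avoiding walk}, J. Stat. Phys., 132 (2008), pp.~1001--1049.

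\bibitem{Hutchcroft} T.~Hutchcroft, \emph{Critical long-range percolation I: High effective dimension}, preprint, 2025.

\bibitem{Lebowitz} J.~L. Lebowitz, \emph{GHS and other inequalities}, Comm. Math. Phys., 35 (1974), pp.~87--92.

\bibitem{NewmanG} C.~M. Newman, \emph{Gaussian correlation inequalities for ferromagnets}, Z. Wahrsch. Verw. Gebiete, 33 (1975), pp.~75--93.

\bibitem{NewmanLY} C.~M. Newman, \emph{Inequalities for Ising models and field theories which obey the Lee--Yang theorem}, Comm. Math. Phys., 41 (1975), pp.~1--9.

\bibitem{OpenAI} OpenAI, \emph{Quenched $\mathrm{SLE}_3$ limits for general weak random-bond Ising models}, preprint, github.com/openai/math, 2026.

\bibitem{Panis} R.~Panis, \emph{Triviality of the scaling limits of critical Ising and $\varphi^4$ models with effective dimension at least four}, arXiv:2309.05797.

\bibitem{VojtaHoyos} T.~Vojta and J.~A. Hoyos, \emph{Criticality and quenched disorder: rare regions vs.\ Harris criterion}, arXiv:1309.0753.

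\end{thebibliography}

\end{document}
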